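\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Cell}{\mathcal C}
\newcommand{\Ent}{\mathbf H}
\newcommand{\e}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\pf}{\noindent\underline{Proof}\ }

\begin{document}

\title{Wolff's inequality without loss\\ for hypersurfaces of constant rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Wolff's inequality, with no factor $\delta^{-\e}$, for every smooth
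hypersurface in $\R^{d+1}$ with $k$ flat directions and $d-k$ nonzero principal
curvatures of arbitrary signs, in the optimal range $p>2+\frac4{d-k}$. When the
nonzero curvatures have one sign, as for the $k$-cones of {\L}aba and Pramanik,
we also prove Wolff's level set estimate without loss at the critical exponent,
and find the order of the best constant below it.
\end{abstract}

In this article we study the exact order of the constant in Wolff's plate
decomposition inequality, for hypersurfaces with any number of flat directions.

Let $0\le k<d$, and put
\[
n=d-k,\qquad p_c=2+\frac4n .
\]
By a {\em surface of rank $n$} we mean a compact subset $S$ of a smooth
hypersurface in $\R^{d+1}$ which has exactly $n$ nonzero principal curvatures at
every point. We call $S$ {\em definite} if at each point these curvatures have
the same sign. {\L}aba and Pramanik \cite{LP} verify their covering assumption
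(A) for three families: nondegenerate surfaces, cones over them, and $k$-cones.
We use the rank condition in place of (A). It holds for all three families, and
$k$-cones are definite (Section \ref{s-ex}). It also holds for tangent
developables of nondegenerate space curves, away from the curve.

For $a\in S$ and small $\delta>0$, the {\em $\delta$-sector} $\Pi_a$ is the
$C\delta$-neighbourhood of the set of points of $S$ whose normal line makes an
angle at most $C\delta^{1/2}$ with that at $a$. Locally it lies in a box with one
side $O(\delta)$, $n$ sides $O(\delta^{1/2})$ and $k$ sides $O(1)$. Let
$\mathcal M_\delta\subset S$ be a set with at most $C$ normals within
$\delta^{1/2}$ of any given direction. We consider functions
\[
f=\sum_{a\in\mathcal M_\delta}f_a,\quad \supp\widehat{f_a}\subset\Pi_a,
\qquad\hbox{and write}\qquad
\|f\|_{p,\delta}=\Big(\sum_a\|f_a\|_p^p\Big)^{1/p}.
\]
This includes the decomposition $f_a=\Xi_a*f$ of \cite{LP}, for which
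$\|f\|_{2,\delta}\approx\|f\|_2$.

Extending the work of Wolff \cite{W} and {\L}aba and Wolff \cite{LW} on circular
cones, {\L}aba and Pramanik proved that
\begin{equation}\label{old}
\|f\|_p\le C_\e\,\delta^{-\frac n2+\frac{n+1}p-\e}\|f\|_{p,\delta}
\qquad\hbox{for all }\e>0,
\end{equation}
if $k<d/3$ and $p>2+\frac8{d-3k}$, or if $k<\frac{3d-3}4$ and
$p>2+\frac{32}{3d-4k-3}$. The full range $p\ge p_c$ in \eqref{old} was reached by
Bourgain and Demeter \cite{BD1}, \cite{BD2} for nondegenerate surfaces and
circular cones, and then by Guo and Oh \cite{GO} for conical surfaces and
$k$-cones, in the latter case with an $\ell^2$ sum on the right. Our main result
removes the $\e$.

\begin{theorem}\label{thm1}
Let $S$ be any surface of rank $n$, and let $p_c<p<\infty$. Then
\begin{equation}\label{main}
\|f\|_p\le C\delta^{-\frac n2+\frac{n+1}p}\|f\|_{p,\delta},
\end{equation}
with $C$ independent of $\delta$ and $f$. If $S$ is definite, then moreover
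\begin{equation}\label{main2}
\|f\|_p\le C\delta^{-\frac n4+\frac{n+2}{2p}}
\Big(\sum_a\|f_a\|_p^2\Big)^{1/2}.
\end{equation}
\end{theorem}

The power of $\delta$ in \eqref{main} is optimal. So is the range of $p$: for
every $d$ and $k$ there is a definite surface for which \eqref{main} fails at
$p=p_c$. However, the level set estimate on which the proofs in \cite{W} and
\cite{LP} are based does survive at $p_c$.

\begin{theorem}\label{thm2}
Let $S$ be a definite surface of rank $n$, for example any $k$-cone.

\smallskip
(i) If $\|f\|_{\infty,\delta}\le1$, then for all $\lambda>0$
\[
|\{|f|>\lambda\}|\le C\lambda^{-p_c}\delta^{-1}\|f\|_{2,\delta}^2 .
\]

(ii) If $2\le p<p_c$, then
$\|f\|_p\le C\delta^{-\frac n2(\frac12-\frac1p)}\|f\|_{p,\delta}$.

\smallskip
(iii) For $p=p_c$, \eqref{main} holds with an extra factor $\log(1/\delta)$.
\end{theorem}

Thus for every $k$-cone we know the best constant in Wolff's inequality, up to a
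bounded factor, for all $p\ge2$ other than $p_c$. Integrating (i) gives
\begin{equation}\label{logform}
\|f\|_{p_c}^{p_c}\le C\log(1/\delta)\,\delta^{-1}\|f\|_{2,\delta}^2
\qquad\hbox{if }\|f\|_{\infty,\delta}\le1,
\end{equation}
and the logarithm here cannot be improved in general. We leave two questions
open. One is whether Theorem \ref{thm2} holds for curvatures of both signs. The
other is the best power of the logarithm in (iii) for the whole class, which lies
between $1/p_c$ and $1$.

The closest estimates without loss that we know of concern $k=0$. For
exponential sums on the paraboloid, the $\e$ was removed above $p_c$ by Bourgain
\cite{B} and Killip and Vi\c san \cite{KV}, using major arcs. For the parabola,
following \cite{GMW} and \cite{DFG}, Du \cite{D1}, \cite{D2} has proved $\ell^2$
forms of Theorem \ref{thm2}, with the sharp logarithm. Wan and Yang \cite{WY}
have proved an $\ell^2$ form of (ii) for positively curved hypersurfaces. For
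$k\ge1$ we know of no earlier case of either theorem, apart from cylinders over
these examples. Heo, Nazarov and Seeger \cite{HNS} obtained endpoint local
smoothing for the wave equation in high dimensions without going through
\eqref{main}.

Theorem \ref{thm1} also sharpens the bound for the dyadic pieces of the
Bochner--Riesz multipliers considered in \cite{LP}.

\begin{corollary}
Let $\phi\in C_0^\infty(\R^{d+1})$ and $\psi\in C_0^\infty(\R)$. Suppose that near
$\supp\phi$ the smooth function $\varrho$ has $\nabla\varrho\ne0$ and that
$\{\varrho=0\}$ has rank $n$. If $\max(p,p')>p_c$, then the $L^p$ multiplier norm
of $\phi\,\psi(\varrho/\delta)$ is $O(\delta^{-\alpha})$, where
$\alpha=(n+1)|\frac12-\frac1p|-\frac12$.
\end{corollary}

To see this, split the multiplier smoothly into sectors. The pieces $f_a$ of the
image of $g$ satisfy $\sum\|f_a\|_p^p\le C\|g\|_p^p$, by interpolation between
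$2$ and $\infty$. Now use \eqref{main} and duality.

The proof of Theorem \ref{thm1} is a bootstrap. Let $D$ be the best constant in a
level set estimate, and let $X$ be a level set at relative height $\lambda$. We
may discard the plates that contain very many points of $X$. For the others we
use the Bourgain--Demeter theorem only over the first and last ranges of scales,
of ratio $L=(D/\lambda)^{O(1)}$. Over the long range in between, we show that the
energy near $X$ does not grow. This gives $D\le CD^\e$. The energy could grow only
if plates served points of $X$ at two well separated times, and our main
geometric result, Lemma \ref{tangency}, shows that this is rare.

Several ideas are borrowed. The multiscale proof of Lemma \ref{tangency} is in
the spirit of \cite{HS} and \cite{G}, and its input at one scale is an
$L^p$-improving inequality like the one behind the Heisenberg Loomis--Whitney
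inequality \cite{FP}. Dividing the energy with constant $1$ is the idea of Tao's
wave tables \cite{T}. For Theorem \ref{thm2} we combine Wolff's two-ends induction
with refined decoupling \cite{GIOW}, as Wang and Wu do in \cite{WW}.


\section{Notation and preliminaries}\label{s-not}

\noindent{\bf General notation.}
The letters $N,R,L,M,K,T,\ell$ denote powers of $2$. We write $A\lesssim B$ if
$A\le CB$ with $C$ independent of all scales and functions, and $A\approx B$ if
also $B\lesssim A$. An estimate containing $\e$ is claimed for all $\e>0$. We use
$\chi_A$ for an indicator function and $|A|$ for measure or cardinality. The set
$\X$ is an arbitrary translate of $\Z^{d+1}$. We put
\[
\gamma(p)=\frac{n+2}p-\frac n2,\qquad\hbox{so that }\gamma(2)=1,\ \gamma(p_c)=0.
\]

\noindent{\bf A normal form.}
After an affine change of variables, our hypersurface is locally the graph of a
function $h(\xi)$, $\xi=(s,u)\in\R^k\times\R^n$, with
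$h=-\frac12\langle A_0u,u\rangle+O(|\xi|^3)$, where $A_0$ is diagonal with entries
$\pm1$. Put $\theta=\theta(\xi)=-\nabla_uh$. Then $(\theta,s)$ are local
coordinates. Since $\nabla h$ has rank $n$, $\nabla_sh=G(\theta)$ depends only on
$\theta$. The function $H=h+\theta\cdot u$ has $dH=G\cdot ds+u\cdot d\theta$, hence
\begin{equation}\label{normal}
H=H_0(\theta)+s\cdot G(\theta),\qquad u=\nabla_\theta H,\qquad
h=H-\theta\cdot\nabla_\theta H .
\end{equation}
The vector $(-G(\theta),\theta,1)$ is normal to the surface.

Replace $H$ by $\rho^{-2}H(\rho\theta,\rho s)$ with $\rho$ small, which is a linear
change of the surface, and cut off $H-\frac12\langle A_0\theta,\theta\rangle$ for
large $\theta$. We may then assume that $H$ is defined for $\theta\in\R^n$,
$|s|\le2$, and that
\begin{itemize}
\item $H_0$, $G$ and their first derivatives vanish at $0$;
\item their derivatives of each order $j\ge2$ are bounded by a constant $C^{(j)}$;
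\item $\|H_{\theta\theta}-A_0\|\le1/10$.
\end{itemize}
All our estimates will be uniform over this class of functions $H$. The definite
case is $A_0=\pm I$.

\medskip\noindent{\bf Dual plates.}
For $x=(y,z,t)\in\R^k\times\R^n\times\R$ let
\[
Z_\theta x=z-t\theta,\qquad Y_\theta x=y+tG(\theta)+G'(\theta)Z_\theta x,
\]
\[
|x|_{\theta,R}=|Y_\theta x|+R^{-1}|Z_\theta x|+R^{-2}|t| .
\]
The unit ball of this norm has volume $\approx R^{n+2}$ and is dual to the
$R^{-2}$-sector at $\theta$. The norm decreases as $R$ grows. We have
\begin{equation}\label{dY}
(v\cdot\nabla_\theta)Y_\theta x=G''(\theta)(v,Z_\theta x),
\end{equation}
and so $|x|_{\theta',R}\approx|x|_{\theta,R}$ when $|\theta-\theta'|\lesssim1/R$.
We write $\phi_{\theta,R}(x)=R^{-n-2}(1+|x|_{\theta,R})^{-E}$, where $E$ may be
taken as large as we like.

\medskip\noindent{\bf Rescaling.}
Let $\U(t)=e^{ith(D)}$, acting on functions of $(y,z)$. We call $\U(t)g$ a
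{\em wave}. Given $\tau$ and $R$, the function
\[
H^*(v,s)=R^2\big(H(\tau+v/R,s)-H(\tau,s)-\nabla_\theta H(\tau,s)\cdot v/R\big)
\]
is again in our class. By \eqref{normal}, the substitution
\[
\theta=\tau+v/R,\qquad x^*=(Y_\tau x,\ Z_\tau x/R,\ t/R^2)
\]
turns the phase $x\cdot(\xi,h(\xi))$ into the corresponding phase for $H^*$, up to
a term independent of $\xi$. Hence, apart from a modulation, it takes waves to
waves. It also takes $|\cdot|_{\theta,RK}$ to $|\cdot|_{v,K}$.

Suppose that $\psi(\xi)$ is supported where $|\theta(\xi)-\tau|\lesssim1/R$ and
$|s|<2$, and that its derivatives $(R^{-1}\partial_\theta)^\alpha\partial_s^\beta\psi$
are bounded. Rescaling and integrating by parts, we find that the kernel of
$\U(t)\psi(D)$ at $(y,z)$ is
\begin{equation}\label{kernel}
O\big(R^{-n}(1+|x|_{\tau,R})^{-E}(1+|t|/R^2)^{2E}\big).
\end{equation}
The constant depends linearly on finitely many of the derivative bounds.


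\section{Families of waves}\label{s-fam}

Let $\Theta=[-\frac12,\frac12)^n$. An {\em $R$-cap} is one of its $R^n$ dyadic
subcubes of side $1/R$; we use the same letter for a cap and for its centre. A
function $\Phi(\theta,x)=\Phi_\theta(x)$ on $\Theta\times\R^{d+1}$, or a subset of
this space, {\em has scale $R$} if it does not depend on $\theta$ within each
$R$-cap. In weights of scale $R$ we replace $\theta$ by the centre of its cap. Let
$\I_R$ be the set of intervals $R^2[j,j+1)$, $j\in\Z$. For an interval $I$, the
symbols $\chi_I$ and $X_I$ refer to the restriction $t\in I$. Put
$d\mu_R=R^{-n-2}d\theta\,dx$ and
\[
\|\Phi\|_{p,R}=\|\Phi\|_{L^p(\mu_R)},\qquad
\|\Phi\|_{q,p,R}=R^{-\frac{n+2}p}\Big(\int_\Theta\|\Phi_\theta\|_p^q\,d\theta\Big)^{1/q}.
\]

\begin{definition}
An {\em $R$-family} is a function $F$ of scale $R$ such that, for each $R$-cap
$\sigma$ and each $I\in\I_R$, we have $F_\sigma(\cdot,t)=\U(t)g_{\sigma,I}$ for
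$t\in I$, where $\widehat{g_{\sigma,I}}$ is supported in
$\{|\theta(\xi)-\sigma|\le C_0/R,\ |s|\le2-1/C_0\}$.
\end{definition}

Constants may depend on $C_0$, but exponents never will. Let $\E_R$ denote
averaging in $\theta$ over $R$-caps. If $F$ is an $R$-family and $R'\le R$, then
$F^{R'}:=\E_{R'}F$ is an $R'$-family. In particular $F^1=\int_\Theta F_\theta\,d\theta$.
By rescaling each $R'$-cap, an estimate for $F^1$ valid for all $R/R'$-families
gives the same estimate for $F^{R'}$, with the norms normalized as above.
Orthogonality at fixed $t$, and interpolation with $p=\infty$, give
\begin{equation}\label{trivial}
\|F^{R'}\|_{2,R'}\lesssim\frac R{R'}\|F\|_{2,R},\qquad
\|\chi_IF^{R'}\|_{p,R'}\lesssim\|F\|_{p,R}\quad(I\in\I_{R'},\ p\ge2).
\end{equation}

To select wave packets from a family we use a reproducing operator. Take
$\psi_\sigma$ as in \eqref{kernel}, equal to $1$ on the set in the definition. For
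$\Phi$ of scale $R$ let
\[
(P\Phi)_\sigma(\cdot,t)=R^{-2}\int_I\U(t-t')\psi_\sigma(D)\Phi_\sigma(\cdot,t')\,dt',
\qquad t\in I\in\I_R .
\]
Then $P\Phi$ is an $R$-family with a larger $C_0$, $PF=F$, and
\begin{equation}\label{Pbound}
|(P\Phi)_\sigma|\lesssim\phi_{\sigma,R}*|\Phi_\sigma| .
\end{equation}
For a set $A$ of scale $R$ we write $F|_A=P(\chi_AF)$, so that $F=F|_A+F|_{A^c}$.

Call a weight $w>0$ {\em slow} if
$w_\theta(x)\lesssim(1+|x-x'|_{\theta,R})^Cw_\theta(x')$. By \eqref{Pbound}, $P$ is
bounded in all the norms above and on $L^p(w\,d\mu_R)$, and $|\Phi|\le w$ implies
$|P\Phi|\lesssim w$. Also $\|F^1\|_{\ell^p(\X)}\lesssim\|F^1\|_p$. Conversely,
estimates on $\X$ which are uniform in $\X$ can be integrated to estimates on
$\R^{d+1}$.

We use the theorem of Bourgain and Demeter in the following form. Fix a
nondegenerate quadratic form on $\R^n$. Let the $\widehat{g_j}$ be supported within
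$O(K^{-2})$ of its graph, over balls of radius $O(1/K)$ whose centres are bounded
and $\gtrsim1/K$-separated. Then
\begin{equation}\label{BD}
\Big\|\sum_jg_j\Big\|_{p_c}\le C_\e K^{n(\frac12-\frac1q)+\e}
\Big(\sum_j\|g_j\|_{p_c}^q\Big)^{1/q}
\end{equation}
for $q=p_c$ \cite{BD2}, and for $q=2$ if the form is definite \cite{BD1}. The
transfer to our surfaces is the iteration of \cite{PS} and \cite{GO}.

\begin{lemma}\label{lossy}
Let $q=p_c$, or let $q=2$ in the definite case. For an $R$-family $F$ and $R'\le R$,
\[
\|F^{R'}\|_{q,p_c,R'}\lesssim(R/R')^\e\|F\|_{q,p_c,R}.
\]
Consequently $\|F^1\|_p\lesssim R^{\gamma(p)+\e}\|F\|_{p,R}$ for $2\le p\le p_c$.
\end{lemma}

\pf We may take $R'=1$ and, by Minkowski's inequality, work on one $I\in\I_R$.
Extend the waves to all times and multiply by a Schwartz function of $t$ adapted to
$I$, with spectrum in $[-R^{-2},R^{-2}]$. By \eqref{kernel} their norms remain
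comparable to the norms on $I$.

Fix a large $K$. At a cost depending only on $K$, we may restrict $s$ to a ball of
radius $K^{-2}$ about some $s_0$, and $\theta$ to one $K^2$-cap. If $\tau$ is a
$T$-cap with $K^2\le T\le R/K$, then after rescaling $\tau$ we have
$H^*_{vv}=H_{\theta\theta}(\tau,s_0)+O(K^{-2})$. So the spectrum lies within
$O(K^{-2})$ of a cylinder over a nondegenerate quadric. By \eqref{BD} and Fubini's
theorem, passing from $T$-caps to $TK$-caps costs $C_\e K^\e$ in our normalization,
because $(n+2)/p_c=n/2$. Choose $K$ with $C_\e\le K^\e$ and iterate, using the
triangle inequality for a last incomplete step. The second claim follows by
interpolation with \eqref{trivial}, applied to $\Phi\mapsto(P\Phi)^1$. \qed

\begin{lemma}\label{reduce}
Theorems \ref{thm1} and \ref{thm2} follow from the estimates below for
$N$-families, where all but the first are for the definite case:
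\begin{align}
\|F^1\|_p&\lesssim\|F\|_{p,N},&&p>p_c,\label{Fa}\\
\|F^1\|_p&\lesssim\|F\|_{2,p,N},&&p>p_c,\label{Fb}\\
\|F^1\|_p&\lesssim N^{\gamma(p)}\|F\|_{p,N},&&2\le p<p_c,\label{Fc}\\
|\{|F^1|>\lambda\}|&\lesssim\lambda^{-p_c}\|F\|_{2,N}^2,&&|F|\le1,\label{Fd}\\
\|F^1\|_{p_c}&\lesssim\log(2N)\|F\|_{p_c,N}.\label{Fe}
\end{align}
\end{lemma}

\pf Take $N\approx\delta^{-1/2}$, and localize $\widehat f$ to a chart as in Section
\ref{s-not}. The normal is a bi-Lipschitz function of $\theta$. So, grouping $O(1)$
terms at a time, we have $f=\sum f_\sigma$ over $N$-caps, with
$\widehat{f_\sigma}(\xi,\xi_{d+1})$ supported where $|\theta(\xi)-\sigma|\lesssim1/N$,
$|s|\le1$ and $|\xi_{d+1}-h(\xi)|\lesssim N^{-2}$. Let $t_I$ be the left endpoint of
$I\in\I_N$, and define $N$-families by
\[
F^{(j)}_\sigma(\cdot,t)=N^{n+2j}\,\U(t-t_I)
\big[(\partial_t-ih(D))^jf_\sigma\big](\cdot,t_I),\qquad t\in I.
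\]
The Taylor series of $\U(-t)f_\sigma(\cdot,t)$ gives
$|f|\le\sum_{j\ge0}|(F^{(j)})^1|/j!$. The support condition and \eqref{kernel} give
$|F^{(j)}_\sigma|\lesssim C^jN^n\phi_{\sigma,N}*|f_\sigma|$. Apply the estimates to
each $F^{(j)}$ and sum in $L^p$, or in the normable space $L^{p_c,\infty}$. \qed


\section{Proof of Theorem \ref{thm1}}\label{s-thm1}

For a finite set $X\subset\R^{d+1}$, the number of its points in a plate is
measured by the slow weight
\[
m_N(\theta,x)=\sum_{x'\in X}(1+|x-x'|_{\theta,N})^{-d-2}.
\]
Since $\int m_N\,d\mu_N\lesssim|X|$, we have
\begin{equation}\label{heavy}
\mu_N\{m_N>\nu\}\lesssim|X|/\nu .
\end{equation}
We call an $N$-family $F$ {\em light} if $|F|\le(1+m_N)^{-1}$. If $|\Phi|\lesssim1$
and $\nu\ge1$, then $(C\nu)^{-1}P(\chi_{\{m_N\le\nu\}}\Phi)$ is light.

The next proposition carries a light family from scale $N/L$ to scale $L$ at
bounded cost. It is proved in Sections \ref{s-tan} and \ref{s-loc}.

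\begin{proposition}\label{middle}
There is $c=c(d)\in(0,1)$ with the following property. Given a finite set $X$ and
$N>L^2$, there is a set $\Omega$ of scale $L$ such that, for every light $N$-family
$F$, the $L$-family $F'=F^L|_\Omega$ satisfies
\begin{equation}\label{mid1}
|F^1-(F')^1|\lesssim L^{-1}\quad\hbox{on }X,
\end{equation}
and, for $2<p<\infty$ and $2\le q\le p$,
\begin{equation}\label{mid2}
\|F'\|_{q,p,L}\lesssim\|F^{N/L}\|_{q,p,N/L}+(L^{-c}|X|)^{1/p}.
\end{equation}
\end{proposition}

Granting this, we prove \eqref{Fa} and \eqref{Fb}. Fix $p>p_c$ and $N$. Let $D\ge1$
be the least number such that the set
\[
X=\{x\in\X:\ |(P\Phi)^1(x)|>\lambda\}
\]
has at most $D\lambda^{-p}\mu_N\{\Phi\ne0\}$ points, for all $\lambda>0$ and all
$\Phi$ of scale $N$ with $|\Phi|\le1$. By \eqref{Pbound}, $D$ is finite.

Take such a $\Phi$, with $\mu_N\{\Phi\neq0\}<\infty$. We may assume that
$\lambda\lesssim1$. Let $\nu=CD\lambda^{-p}$ with $C$ large. By \eqref{heavy} and the
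definition of $D$, the contribution of $\chi_{\{m_N>\nu\}}\Phi$ exceeds $\lambda/2$
on at most half of $X$. So $F=P(\chi_{\{m_N\le\nu\}}\Phi)$ has $|F^1|>\lambda/2$ on
half of $X$, and $F/(C\nu)$ is light. Apply Lemma \ref{lossy} from $N$ to $N/L$,
Proposition \ref{middle} from $N/L$ to $L$, and Lemma \ref{lossy} from $L$ to $1$.
With $q$ as in that lemma, we obtain
\[
\lambda|X|^{1/p_c}\lesssim
L^\e\big(\|\Phi\|_{q,p_c,N}+\nu(L^{-c}|X|)^{1/p_c}\big).
\]
If $N\le L^2$, the same holds by Lemma \ref{lossy} alone. For small $\e$, the choice
$L\approx C_\e(\nu/\lambda)^{2p_c/c}$ lets us absorb the last term. After renaming
$\e$ we have
\begin{equation}\label{boot}
|X|\lesssim(D/\lambda)^\e\lambda^{-p_c}\|\Phi\|_{q,p_c,N}^{p_c}.
\end{equation}
With $q=p_c$ and $\e<\min(1,p-p_c)$ this gives $D\lesssim D^\e$, hence $D\lesssim1$.
Thus $\Phi\mapsto(P\Phi)^1$ is of restricted weak type $(p,p)$ for every $p>p_c$,
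uniformly in $N$. Real interpolation yields \eqref{Fa}.

Now let $S$ be definite, and suppose that $\Phi_\theta=0$ outside a union of caps of
measure $\kappa$. Then $X$ is empty unless $\lambda\lesssim\kappa$. By \eqref{boot}
with $q=2$ and H\"older's inequality,
\[
|X|\lesssim\lambda^{-p_c-\e}\kappa^{p_c/2-1}\mu_N\{\Phi\ne0\}
\lesssim\kappa^{p-p_c/2-1-\e}\lambda^{-p}\mu_N\{\Phi\ne0\}
\]
for all $p>p_c+\e$. By interpolation,
$\|F^1\|_p^p\lesssim\kappa^{p-p_c/2-1-\e}\|F\|_{p,N}^p$ for every family $F$ living on
these caps.

Finally let $\|F\|_{2,p,N}=1$. Group the caps according to the least $j\ge0$ with
$N^{-(n+2)/p}\|F_\theta\|_p\le2^j$. The $j$-th group has $\kappa\lesssim4^{-j}$, so its
contribution to $F^1$ has $L^p$ norm $\lesssim2^{-j(p-p_c-2\e)/p}$. Summing in $j$
gives \eqref{Fb}. \qed


\section{A tangency estimate}\label{s-tan}

We say that $x$ and $x'$ are {\em $\Lambda$-tangent at $(\theta,R)$} if
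\[
|x-x'|_{\theta,R}\le\Lambda,\qquad\Lambda^{-1}R^2\le|t-t'|\le R^2 .
\]
For the circular cone in $\R^3$ this is Wolff's tangency of circles.

Let $M^3\le R$, and let $\tau$ be an $R/M$-cap. Choose orthonormal coordinates in
$\R^k$ in which the components $Q_1,\dots,Q_k$ of $Q=G''(\tau)$ are orthogonal in the
Hilbert--Schmidt sense, and let $\lambda_j\lesssim1$ be their norms. Put
$e_j(b)=\max(1,\lambda_jb^2)$. An {\em envelope} for $\tau$ is a translate of
\[
\{x:\ |(Y_\tau x)_j|\le e_j(M)\hbox{ for all }j,\ |Z_\tau x|_\infty\le MR,\ |t|\le R^2\}.
\]
By \eqref{dY}, for each $\theta\in\tau$ a fixed dilate of this box contains the slab
\begin{equation}\label{slab}
\{x:\ |Y_\theta x|_\infty\le1,\ |Z_\theta x|_\infty\le MR,\ |t|\le R^2\}.
\end{equation}
The following lemma says that plates which are sparse in the envelopes carry few
tangencies.

\begin{lemma}\label{tangency}
For each $\beta\in(0,1)$ there is $c=c(\beta,d)>0$ such that the following holds for
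large $M$, $R\ge M^3$ and $\Lambda=M^c$. Let $\Theta_*$ be the part of a translate of
$R^{-1}\Z^n$ that lies in $\Theta$. Let $X$ be finite and
$\B\subset X\times\Theta_*$. Let $B_\theta$ be the union of the unit
$|\cdot|_{\theta,R}$-balls about the points $x$ with $(x,\theta)\in\B$. Assume that:

\smallskip
(a) there is an at most $\Lambda$-to-one map $(x,\theta)\mapsto(x',\theta)$ from $\B$
to $X\times\Theta_*$ such that $x$ and $x'$ are $\Lambda$-tangent at $(\theta,R)$;

\smallskip
(b) $\sum_{\theta\in\Theta_*\cap\tau}|B_\theta\cap W|\le M^{n-\beta}|W|$ for every
$R/M$-cap $\tau$ and every envelope $W$ for $\tau$.

\smallskip\noindent
Then $|\B|\le M^{-c}R^n|X|$.
\end{lemma}

\pf Write $|\B|=\varrho R^n|X|>0$. Let $l$ be a large integer, and let $K$ be the
largest power of $2$ with $K^l\le M$. In this proof $C$ depends only on $d$. Since $M$
is large, additive terms $O(1)$ may be absorbed in $\log\Lambda$.

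\medskip{\it Step 1: a quadratic model.}
Choose a cap $\tau$ that carries at least $\varrho M^n|X|$ pairs of $\B$. Write the
points of $\Theta_*\cap\tau$ as $\theta=\theta_0+v/R$, $v\in\{0,\dots,M-1\}^n$. From
now on $(y,z,t)$ denotes the coordinates
$(Y_{\theta_0}x,Z_{\theta_0}x/R,t/R^2)$. A point and its partner satisfy
$|z-z'|\lesssim M$ and $|t-t'|\le1$.

Divide space into boxes $\R^k\times(M\hbox{-cube})\times(\hbox{unit interval})$. Some
box contains the point $x$ of $\gtrsim\varrho M^n|X_0|>0$ pairs, where $X_0$ is the
part of $X$ in a fixed dilate of the box, large enough to contain all partners. After
a translation, $|z|\lesssim M$ and $|t|\lesssim1$ on $X_0$. There
$Z_\theta/R=\mathsf Z_v$ and, by \eqref{dY}, $Y_\theta=\mathsf Y_v+O(M^3/R)$, where
\[
\mathsf Z_v=z-tv,\qquad \mathsf Y_v=y+Q(v,z)-\tfrac t2Q(v,v).
\]
These linear functions of $x$ obey
\begin{equation}\label{transport}
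\begin{aligned}
\mathsf Z_w&=\mathsf Z_v-t(w-v),\\
\mathsf Y_w&=\mathsf Y_v+Q(w-v,\mathsf Z_v)-\tfrac t2Q(w-v,w-v).
\end{aligned}
\end{equation}

Keeping a fraction $\gtrsim K^{-4}$ of the pairs, we confine each of $t$ and $t'$ to an
interval of length $K^{-2}$. Then $t'-t=\kappa+O(K^{-2})$ for a fixed $\kappa$ with
$\Lambda^{-1}\le|\kappa|\le1$. Choose one of the remaining pairs $(x,v)$ uniformly at
random, and let $x'$ be its partner. Let $\Ent$ denote Shannon entropy, and put
\[
\Delta=n\log M-\Ent(v\mid x),\qquad\Delta'=n\log M-\Ent(v\mid x').
\]
We have $\Ent(x),\Ent(x')\le\log|X_0|$, and $\Ent(x',v)\ge\Ent(x,v)-\log\Lambda$ by (a).
Hence
\begin{equation}\label{Delta}
\Delta+\Delta'\le2\log(1/\varrho)+8\log K+C\log\Lambda .
\end{equation}

Let $[\,\cdot\,]_b$ denote rounding each coordinate down to a multiple of $b$. The
{\em cell at scale $b$} is the random variable
\[
\Cell_b=\Big(w,\ \big([\mathsf Y_{w,j}(x)]_{e_j(b)}\big)_{j\le k},\
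[\mathsf Z_w(x)]_b\Big),\qquad w=[v]_b .
\]
Its volume is $V(b)=b^{2n}\prod_je_j(b)$. By \eqref{transport},
$\Ent(\Cell_B\mid\Cell_b)=O(1)$ for $b\le B$.

\medskip{\it Step 2: one scale.}
Let $1\le i\le l-1$ and $a=K^{i-1}$, $b=K^i$, $B=K^{i+1}$. Put
\[
\Delta_i=2n\log K-\Ent([v]_a\mid[v]_B,x)\ge0,
\]
and define $\Delta_i'$ in the same way with $x'$. By the chain rule,
$\sum\Delta_i\le2\Delta$ and $\sum\Delta_i'\le2\Delta'$. Call $i$ {\em regular} if no
$\lambda_j$ lies in $(B^{-2},b^{-2})$. We claim that for regular $i$
\begin{equation}\label{onescale}
\Ent(\Cell_b\mid\Cell_B)\ge\log\frac{V(B)}{V(b)}-C(\Delta_i+\Delta_i'+\log\Lambda).
\end{equation}

Call $j$ {\em active} if $\lambda_jb^2\ge1$, and let $d'$ be $n$ plus the number of
active indices. The other indices have $e_j(b)=e_j(B)=1$, so $V(B)/V(b)=K^{2d'}$. With
$w=[v]_B$, define
\[
\omega=\Big[\frac{v-w}B\Big]_{K^{-2}},\qquad
\zeta=\Big[\Big(\Big(\frac{\mathsf Y_{w,j}(x)}{\lambda_jB^2}\Big)_{j\ {\rm active}},\
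\frac{\mathsf Z_w(x)}B\Big)\Big]_{K^{-2}}\in\R^{d'},
\]
and define $\zeta'$ in the same way with $x'$. Applying \eqref{transport} to $x'-x$,
and using $B\ge K^2$ and $\lambda_jB^2\ge K^2$, we get
\begin{equation}\label{relation}
\zeta'-\zeta=\kappa\Gamma(\omega)+O(\Lambda K^{-2}),\qquad
\Gamma(\omega)=\Big(\Big(-\frac{Q_j(\omega,\omega)}{2\lambda_j}\Big)_{j\ {\rm active}},\ \omega\Big).
\end{equation}
Consider the deficiencies
\[
D=2d'\log K-\Ent(\zeta\mid\Cell_B),\qquad D'=2d'\log K-\Ent(\zeta'\mid\Cell_B),
\]
\[
D^*=2(d'+n)\log K-\Ent(\zeta,\zeta',\omega\mid\Cell_B).
\]
Given $\Cell_B$, the point $\zeta$ lies in a unit cube and $\zeta'$ in a cube of side
$O(\Lambda)$. So $D\ge0$ and $D'\ge-C\log\Lambda$. Both $\zeta$ and $\Cell_B$ are
functions of $(x,w)$, hence
\begin{equation}\label{fibre}
\Ent(\omega\mid\zeta,\Cell_B)\ge2n\log K-\Delta_i .
\end{equation}
Likewise $(x',w)$ determines $\zeta'$, and by \eqref{transport} it leaves at most
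$\Lambda^C$ choices for $\Cell_B$. Therefore
\begin{equation}\label{upperD}
D^*\le D+\Delta_i,\qquad D^*\le D'+\Delta_i'+C\log\Lambda .
\end{equation}

For a lower bound on $D^*$ we use curvature. The forms $Q_j/\lambda_j$ are orthonormal,
so $\eta\cdot\Gamma(\omega)$ is a quadratic polynomial whose largest coefficient is
$\approx|\eta|$. By van der Corput's lemma, the image of Lebesgue measure on $[0,1]^n$
under $\kappa\Gamma$ has Fourier transform $O(\Lambda(1+|\eta|)^{-1/2})$. Let
$\frac1r=\frac12+\frac1{4d}$. Since $L^r(\R^{d'})$ embeds in the Sobolev space of
order $-1/4$,
\[
\int_{\R^{d'}}\int_{[0,1]^n}g(\zeta)\,g'(\zeta+\kappa\Gamma(\omega))\,d\omega\,d\zeta
\lesssim\Lambda\|g\|_r\|g'\|_r .
\]
Now let $g,g'\ge0$ be functions on $K^{-2}\Z^{d'}$. Spread the values of $g$ over
cubes of side $K^{-2}$, and those of $g'$ over cubes of side $O(\Lambda K^{-2})$. We
obtain
\[
\sum g(\zeta)g'(\zeta')\le
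\Lambda^CK^{2(d'+n)-4d'/r}\|g\|_{\ell^r}\|g'\|_{\ell^r},
\]
where the sum is over all lattice triples $(\zeta,\zeta',\omega)$ satisfying
\eqref{relation}. Condition on a value of $\Cell_B$, and let $g^r$ and $g'^r$ be the
laws of $\zeta$ and $\zeta'$. By Jensen's inequality, the logarithm of the sum is at
least $\Ent(\zeta,\zeta',\omega)-(\Ent(\zeta)+\Ent(\zeta'))/r$. Averaging over
$\Cell_B$ gives
\[
D^*\ge(D+D')/r-C\log\Lambda .
\]
As $r<2$, comparison with \eqref{upperD} shows that
$D\le C(\Delta_i+\Delta_i'+\log\Lambda)$.

Finally, suppose that $\Cell_b$ and $\Cell_B$ are known. There are $K^n$ choices for
$\omega$ and $O(K^n)$ for $[\mathsf Z_w(x)]_a$. Once these are made, \eqref{transport}
determines each active $\mathsf Y_{w,j}(x)$ to within
$O(\lambda_j(b^2+Ba+K^{-2}B^2))=O(\lambda_jb^2)$, because $t$ is known to within
$K^{-2}$. Thus $\Ent(\zeta,\omega\mid\Cell_b,\Cell_B)\le2n\log K+O(1)$. With
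\eqref{fibre} this gives
\[
\Ent(\Cell_b\mid\Cell_B)\ge\Ent(\zeta,\omega\mid\Cell_B)-2n\log K-O(1)
\ge2d'\log K-D-\Delta_i-O(1),
\]
which proves \eqref{onescale}.

\medskip{\it Step 3: summing over scales.}
Add the increments $\Ent(\Cell_b)-\Ent(\Cell_B)$ along the sequence $1,K,\dots,K^l,M$.
All but $k+2$ of them are covered by \eqref{onescale}. Each of the others is at least
$-O(1)$ and has volume ratio $O(K^C)$. Hence
\[
\Ent(\Cell_1)-\Ent(\Cell_M)\ge\log V(M)-C(\log K+\Delta+\Delta'+l\log\Lambda).
\]
On the other hand, $\Cell_M$ confines $x$ to $O(1)$ envelopes. Each possible value of
$\Cell_1$ gives a unit ball in some $B_\theta$, and for fixed $\theta$ these balls have
bounded overlap. So by (b) there are $\lesssim M^{-\beta}V(M)$ such values. Using
\eqref{Delta}, we conclude that
\[
\beta\log M\le C(l^{-1}+lc)\log M+C\log(1/\varrho).
\]
Take $l\ge4C/\beta$ and $c=l^{-2}$. Then $\varrho\le M^{-c}$. \qed

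\begin{corollary}\label{tancor}
There is $\eta=\eta(d)\in(0,1)$ with the following property. Let $X$ be finite,
$R\le N$, $\ell=\min(R,N/R)$ and $\Lambda\lesssim\ell^\eta$. For $x\in X$ let
$\Theta(x)$ be the set of $\theta\in\Theta$ such that $x$ is $\Lambda$-tangent at
$(\theta,R)$ to some point of $X$. Then
\[
\sum_{x\in X}\int_{\Theta(x)}\frac{d\theta}{1+m_N(\theta,x)}\lesssim\ell^{-\eta}|X| .
\]
\end{corollary}

\pf We may assume that $\ell$ is large, and consider only pairs with
$m_N(\theta,x)\le\ell^\eta$. Let $\B$ be the set of such pairs with
$\theta\in\Theta(x)\cap\Theta_*$. For fixed $\theta$, a $|\cdot|_{\theta,N}$-ball of
radius $\rho\ge1$ contains $\lesssim\rho^{d+2}\ell^\eta$ of their points $x$. So any
choice of partners is $O(\ell^{(d+3)\eta})$-to-one.

Take $M\approx\ell^{1/3}$ with $M^3\le\ell$. As $MR\le N$, each translate of
\eqref{slab} meets $O(\ell^\eta)$ of the balls that form $B_\theta$. Tiling by these
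translates gives $|B_\theta\cap W|\lesssim\ell^\eta M^{-n}|W|$ for each envelope $W$.
If $\eta$ is small, Lemma \ref{tangency} applies with $\beta=1/2$ and gives
$|\B|\le\ell^{-\eta}R^n|X|$. Now average over the translates $\Theta_*$. \qed


\section{Localization and the proof of Proposition \ref{middle}}\label{s-loc}

Let $\eta$ be as in Corollary \ref{tancor}, and put $\eta_1=\eta/(4d+6)$. For an
$L$-cap $\tau$, let $\Omega_\tau$ be the set of $x^*$ for which there is $x\in X$ with
\begin{equation}\label{Omega}
|x^*-x|_{\tau,L}\le L^{\eta_1},\qquad|t^*-t|\le L^2 .
\end{equation}
Let $\Omega=\bigcup\tau\times\Omega_\tau$. Then \eqref{mid1} follows from
\eqref{Pbound}, since $|F^L|\le1$ and $P$ integrates over one interval of $\I_L$.

Put $N_1=N/L$ and $\rho=\E_{N_1}\big((1+m_N)^{-1}\big)$. This weight is slow at scale
$N_1$, with exponent $d+2$. The main step towards \eqref{mid2} is an $L^2$ estimate
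without the factor $R/R'$ of \eqref{trivial}.

\begin{lemma}\label{energy}
There are numbers $e_\tau\ge0$ with $\avg_\tau e_\tau\lesssim L^{-\eta/2}|X|$ such that
the following holds. If $\Psi$ is an $N_1$-family with $|\Psi|\le\rho$, then
$\Psi^L_\tau=u_\tau+v_\tau$ on $\Omega_\tau$, where
\[
L^{-n-2}\int_{\Omega_\tau}|u_\tau|^2\lesssim
\avg_{\theta\in\tau}N_1^{-n-2}\|\Psi_\theta\|_2^2,\qquad
L^{-n-2}\int_{\Omega_\tau}|v_\tau|\le e_\tau .
\]
\end{lemma}

\pf {\it Step 1: the scales.}
Let $L_i=2^{i^2}L$, for those $i\ge0$ with $L_i^2\le N$. We list our scales from both
ends towards the middle:
\[
(R_1,R_2,R_3,R_4,R_5,\dots)=(N/L_0,\ L_1,\ N/L_1,\ L_2,\ N/L_2,\ \dots),
\]
omitting the last entry if it is a repetition. Let $R_j^-$ be the next smaller number
among these and $L$. Then $R_j/R_j^-\le4^{j+1}$ and
$\min(R_j,N/R_j)=L_{\lfloor j/2\rfloor}$. Put
$\Lambda_j=L_{\lfloor j/2\rfloor}^\eta$. We use the shifted grids $\I_R'=t_0+\I_R$,
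where $t_0\in[0,N_1^2]$ will be chosen at the end.

\medskip{\it Step 2: dividing the energy.}
Fix a real $\psi\in C_0^\infty(\R^n)$ with $\sum_{a\in\Z^n}\psi(\cdot-a)^2=1$. Let
$0\le\omega_j(s)\le1$ be equal to $1$ for $|s|\le2-\frac1{C_0j}$ and to $0$ for
$|s|\ge2-\frac1{C_0(j+1)}$, with $\partial^\beta\omega_j=O(j^{2|\beta|})$. For
$\sigma\in R_j^{-1}\Z^n$ put
$\psi_{j,\sigma}(\xi)=\psi(R_j(\theta(\xi)-\sigma))\,\omega_j(s)$.

Let $J\in\I'_{R_j}$ have left endpoint $t_J$, and let $I$ run over the intervals of
$\I'_{R_j^-}$ in $J$. Let $B_{I,\sigma}$ be the set of $(y,z)$ such that $(y,z,t_J)$ is
within $|\cdot|_{\sigma,R_j}$-distance $\Lambda_j$ of $X_I$, but not of
$X_J\setminus X_I$. Define
\[
A_I=\U(-t_J)\sum_\sigma\psi_{j,\sigma}(D)\,\chi_{B_{I,\sigma}}\,\psi_{j,\sigma}(D)\ \U(t_J).
\]
For fixed $\sigma$ the sets $B_{I,\sigma}$ are disjoint. So the $A_I$ are positive
operators on $L^2(\R^d)$ with $\sum_{I\subset J}A_I\le1$, and therefore
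\begin{equation}\label{one}
\sum_{I\subset J}\|A_Ig\|_2^2\le\|g\|_2^2 .
\end{equation}
For $x\in X$, let $A_j^x=A_I$, where $t\in I\in\I'_{R_j^-}$. Let $\A_j^x$ be the product
of $A_1^x,\dots,A_j^x$, arranged so that the scales increase from left to right, and let
$\A_0^x=1$. The full product $\A^x$ depends only on the interval of $\I_L'$ containing
$t$.

Given $x^*\in\Omega_\tau$, choose $x$ as in \eqref{Omega}, measurably. Write
$\Psi_\theta=\U(\cdot)g_\theta$ on the interval of $\I_{N_1}$ that contains $t^*$. Put
$g=\avg_{\theta\in\tau}g_\theta$ and
\[
u_\tau(x^*)=\U(t^*)\A^xg\,(y^*,z^*).
\]
Each interval of $\I'_L$ is used for a set of times $t^*$ of length at most $3L^2$.
Those used with a given $g$ lie in at most three intervals of $\I'_{N_1}$. Iterating
\eqref{one}, we see that $g$ contributes $\lesssim L^2\|g\|_2^2$ to $\int|u_\tau|^2$.
By orthogonality, $\|g\|_2^2\lesssim(L/N_1)^n\avg\|g_\theta\|_2^2$. This proves the
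bound for $u_\tau$.

\medskip{\it Step 3: the error.}
The remainder $v_\tau(x^*)$ is the average over $\theta\in\tau$ of
\[
\sum_jv_j,\qquad v_j=\U(t^*)(\A_{j-1}^x-\A_j^x)g_\theta\,(y^*,z^*).
\]
In $\A_j^xg_\theta$, the factor $A_j^x$ acts on a function on whose spectrum
$\omega_j=1$. So $v_j$ is obtained from $\U(t^*)\A_j^xg_\theta$ by replacing the sets
$B_{I,\sigma}$ in that factor by their complements.

Following the spectra from right to left, we see that at a scale $R$ only the $O(1)$
values of $\sigma$ with $|\sigma-\theta|\lesssim1/R$ contribute; here we use that the
scales are distinct powers of $2$. The reference time of the factor at scale $R$ differs
by $O(R^2)$ from that of its left neighbour, or from $t^*$. Thus $v_j$ is a sum of at
most $C^j$ terms. Each consists of $2j$ convolutions in $(y,z)$, with indicator
functions between them, applied to $\U(t')g_\theta$, where $|t'-t|\le N_1^2$.

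Let $x_1,\dots,x_{2j}\in\R^{d+1}$ be the displacements in these convolutions, from left
to right. Let $\Xi=\prod_i(1+|x_i|_{\theta,R})$, where each $x_i$ is measured at its own
scale $R$. By \eqref{kernel}, the integral of $\Xi^{d+3}$ against the product of the
absolute values of the kernels is at most $(Cj)^{Cj}$. At the final point
$x^*-\sum x_i$, the slowness of $\rho$ and \eqref{kernel} give
\[
|\U(t')g_\theta|\lesssim\rho(\theta,x)(L^{\eta_1}\Xi)^{d+2}.
\]

Let $x''$ be the point at which the complemented indicator is evaluated. All the factors
to its left have scale at most $R_j$, so $|x''-x|_{\sigma,R_j}\lesssim L^{\eta_1}\Xi$.
If this distance exceeds $\Lambda_j$, we may insert a factor
$CL^{\eta_1}\Xi/\Lambda_j$. Otherwise $x''$ can miss $B_{I,\sigma}$ only because it is
also within $\Lambda_j$ of some $x'\in X_J\setminus X_I$. In that case one of the
following holds:
\begin{itemize}
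\item $t$ is within $R_j^2/\Lambda_j$ of an endpoint of $I$. Let $X_j$ be the set of
such $x$.
\item $x$ is $C\Lambda_j$-tangent to $x'$ at $(\theta',R_j)$, for all $\theta'$ in the
$N_1$-cap of $\theta$.
\end{itemize}
Let $\Theta_j(x)$ be the set in Corollary \ref{tancor} with $R=R_j$ and
$\Lambda=C\Lambda_j$. We have shown that
\[
|v_j|\le(Cj)^{Cj}L^{(d+3)\eta_1}
\Big(\Lambda_j^{-1}+\chi_{X_j}(x)+\E_{N_1}\frac{\chi_{\Theta_j(x)}}{1+m_N(\cdot,x)}(\theta)\Big).
\]

The points $x^*$ attached to one $x$ have volume $\lesssim L^{d\eta_1}L^{n+2}$. So we may
define $e_\tau$ by multiplying the right side by $CL^{d\eta_1}$, summing over $j$ and
$x\in X$, and averaging over $\theta\in\tau$. This number does not depend on $\Psi$. The
mean of $|X_j|$ over $t_0$ is $\lesssim16^j\Lambda_j^{-1}|X|$. By Corollary
\ref{tancor}, there is therefore a $t_0$ with
\[
\avg_\tau e_\tau\lesssim L^{(2d+3)\eta_1}|X|
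\sum_{j\ge1}(Cj)^{Cj}\big(2^{\lfloor j/2\rfloor^2}L\big)^{-\eta}
\lesssim L^{-\eta/2}|X| .
\]
\qed

\bigskip
\noindent\underline{Proof of \eqref{mid2}.}
Let $\Psi=F^{N_1}$, so that $|\Psi|\le\rho\le1$. Put
$a_\theta=N_1^{-(n+2)/p}\|\Psi_\theta\|_p$ and
$\bar a_\tau^{\,2}=\avg_{\theta\in\tau}a_\theta^2$. Fix $\tau$ with $\bar a_\tau>0$ and
a level $0<\lambda\le1$. For $\theta\in\tau$ let
$A=\{|\Psi_\theta|>c'\lambda a_\theta/\bar a_\tau\}$. If $c'$ is small, then
$\Psi|_{A^c}$ contributes at most $\lambda/2$ to $F^L_\tau$. Lemma \ref{energy} applies
to a fixed multiple of $\Psi|_A$, and gives
\[
L^{-n-2}|\Omega_\tau\cap\{|F^L_\tau|>\lambda\}|\lesssim
\lambda^{-2}\avg_{\theta\in\tau}N_1^{-n-2}\|\chi_A\Psi_\theta\|_2^2+\lambda^{-1}e_\tau .
\]
Integrating against $\lambda^{p-1}d\lambda$ over $(0,1]$, we get
\[
L^{-n-2}\int_{\Omega_\tau}|F^L_\tau|^p\lesssim
\avg_{\theta\in\tau}\,(\bar a_\tau/a_\theta)^{p-2}a_\theta^p+e_\tau
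=\bar a_\tau^{\,p}+e_\tau .
\]
Take $p$-th roots and then the $L^q$ norm in $\tau$. Since $2\le q\le p$, this gives
\eqref{mid2} with $c=\eta/2$. The proofs of Proposition \ref{middle} and Theorem
\ref{thm1} are complete. \qed


\section{An estimate below the critical exponent}\label{s-sub}

For an $R$-family $F$ and an exponent $E>d$, define
\[
\widetilde F_\theta(x)^2=R^{-n}\int_{\R^d}|F_\theta(x-(e,0))|^2(1+|(e,0)|_{\theta,R})^{-E}\,de,
\qquad\Sigma_M(F)=\E_{R/M}\widetilde F^2 .
\]
It follows from \eqref{kernel} that $|F_\theta(x')|\lesssim\widetilde F_\theta(x)$ when
$|x-x'|_{\theta,R}\lesssim1$ and $t,t'$ lie in the same interval of $\I_R$. In the same
way,
\begin{equation}\label{tilde}
\|\widetilde F\|_{p,R}\lesssim\|F\|_{p,R}\quad(p\ge2),\qquad
\sum_j\big(\widetilde{F|_{A_j}}\big)^2\lesssim\widetilde F^2
\end{equation}
if the sets $A_j$ have bounded overlap. We will show that the loss $R^{\gamma(p)}$ in
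Lemma \ref{lossy} disappears, for $p$ near $p_c$, if the square functions $\Sigma_M(F)$
decay with $M$. Two lemmas are needed. The first is related to the high frequency lemma
of \cite{GMW}.

\begin{lemma}\label{average}
There is $c_1=c_1(d)\in(0,1)$ such that the following holds for $|p-p_c|\le1/n$. If $F$
is an $N$-family and $M\le R\le N$, then
\[
\Sigma_M(F^R)\lesssim(R/N)^n\,\Sigma_{MN/R}(F)+\sum_{R<T\le N}W_T^2,
\]
where for each $J\in\I_T$
\[
\|\chi_JW_T\|_{p,R}\lesssim\Big(\frac R{MT}\Big)^{c_1}
\Big(\frac TR\Big)^{\gamma(p)}\|\chi_JF^T\|_{p,T}.
\]
Here the exponent $E$ on the left is larger by $d+1$ than the one on the right.
\end{lemma}

Note that the $p/2$-th power of the first term has $\mu_R$-integral equal to
$(N/R)^{p\gamma(p)}\int\Sigma_{MN/R}(F)^{p/2}d\mu_N$.

\medskip
\pf By rescaling we may take $M=R$. Call two $T$-caps {\em separated} if their centres
are at least $C_1/T$ apart, where $C_1$ is large compared with $C_0$. For each $R$-cap,
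expand $|F^R|^2$ over pairs of $N$-caps, and group these under maximal separated pairs of
ancestors. The pairs that are left over are within $O(1/N)$ of each other, and they give
the first term. The maximal pairs $(\sigma,\sigma')$ of $T$-caps have
$|\sigma-\sigma'|\approx1/T$, and they give $(R/T)^n$ times
\[
\mathcal Q=T^{-n}\sum_{(\sigma,\sigma')}\phi^\sigma*\big(F^T_\sigma\overline{F^T_{\sigma'}}\big).
\]
Here $\phi^\sigma$ is the kernel on $\R^d$ from the definition of $\widetilde{F^R}$. Put
$W_T^2=(R/T)^n|\mathcal Q|$. We must show that
\[
\|\chi_J\mathcal Q\|_{p/2}\lesssim
T^{-2c_1}\Big(\int\|\chi_JF^T_\theta\|_p^p\,d\theta\Big)^{2/p}.
\]
Inserting $P$ in both factors, we may regard $\mathcal Q$ as a sesquilinear operator on
arbitrary functions of scale $T$. The bound holds with $c_1=0$ for $p=2$ and $p=\infty$.
By interpolation it is enough to gain a power of $T$ for $p=4$.

Extend the waves from $J$ and multiply by a time cutoff with spectrum in
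$[-T^{-2},T^{-2}]$. By Plancherel's theorem it suffices to show that each
$\zeta\in\R^{d+1}$ lies in the spectrum of $O(T^{n-1/6})$ terms. Let
$\varphi_\zeta(\vartheta)=\zeta\cdot(-G(\vartheta),\vartheta,1)$. If $\zeta$ is the point
of the surface with parameters $(\theta,s)$, then by \eqref{normal}
\[
\varphi_\zeta(\vartheta)=H_0(\vartheta)-
\big[H(\vartheta,s)-H(\theta,s)-\nabla_\theta H(\theta,s)\cdot(\vartheta-\theta)\big].
\]
Subtract two such identities. For $\zeta$ in the spectrum of the term
$(\sigma,\sigma')$, we find that $|\nabla\varphi_\zeta(\sigma)|\approx T^{-1}$, and that
$|\varphi_\zeta|\lesssim T^{-2}$ throughout the cap $\sigma$.

Divide $\Theta$ into cubes of side $\approx T^{-2/3}$. On each of them, $\varphi_\zeta$
differs from its quadratic Taylor polynomial by $O(T^{-2})$, and the gradients differ by
$O(T^{-4/3})$. If the cube contains a cap $\sigma$ as above and $T$ is large, then the
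polynomial has supremum $\gtrsim T^{-5/3}$ on the cube. By the sublevel set estimate for
quadratic polynomials, it is $O(T^{-2})$ on a fraction $O(T^{-1/6})$ of the cube. This
gives the count. \qed

\medskip
In the rest of this section and in the next, $S$ is definite. The second lemma is refined
decoupling \cite{GIOW} for our surfaces, in the weighted form of \cite{CIW}.

\begin{lemma}\label{refined}
Let $X\subset\X$ be finite and $r=(n+2)/2$. For every $L$-family $F$,
\[
\sum_{x\in X}|F^1(x)|^2\lesssim L^\e\int|F|^2m_L^{1/r}\,d\mu_L .
\]
\end{lemma}

\pf Note that $r$ is dual to $p_c/2$. We go from scale $1$ to scale $L$ in $O(1/\e)$ steps
of ratio at most $K\approx L^\e$. At each scale $R$ we construct a weight $w\ge0$ of scale
$R$ such that $\sum_X|F^1|^2$ is bounded by $\int|F^R|^2w\,d\mu_R$, with a loss
$C_\e K^\e$ for each step, and such that for all $\theta$
\begin{equation}\label{test}
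R^{-n-2}\int w_\theta^r\,\varphi\lesssim\sum_{x\in X}\varphi(x)
\end{equation}
whenever $0<\varphi(x)\lesssim(1+K^{-3}|x-x'|_{\theta,R})^{d+2}\varphi(x')$ for all $x,x'$.
For $R=1$ take $w=\sum_{x\in X}\phi_{0,1}(\cdot-x)$.

Let $R'\le KR$ be the next scale. For an $R$-cap $\tau$, tile space by boxes $B$
comparable to $|\cdot|_{\tau,R}$-balls of radius $K^3$, with centres $x_B$. Put
$\omega_B=(1+K^{-3}|\cdot-x_B|_{\tau,R})^{-d-2}$. In this paragraph, norms of functions
indexed by $\tau$ use the measure $R^{-n-2}dx$, and those indexed by $\theta$ use
$R'^{-n-2}dx$. Apply Lemma \ref{lossy} with $q=2$ to $F^{R'}|_{\tau\times3B}$. On $B$ the
rest of $F^{R'}$ gains any power of $K$, by \eqref{Pbound}. With
$w_B=\|\chi_Bw_\tau\|_r$ we obtain
\[
R^{-n-2}\int_B|F_\tau^R|^2w_\tau\le w_B\|\chi_BF_\tau^R\|_{p_c}^2
\lesssim K^\e w_B\avg_{\theta\in\tau}\|\omega_BF_\theta^{R'}\|_{p_c}^2 .
\]
By duality the last squared norm is the integral of
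$\omega_B^2|F_\theta^{R'}|^2v_{B,\theta}$, for some $v_{B,\theta}\ge0$ with
$\|v_{B,\theta}\|_r=1$. The new weight is $w'_\theta=\sum_Bw_B\omega_B^2v_{B,\theta}$. We
have $(w'_\theta)^r\lesssim\sum_Bw_B^r\omega_B^2v_{B,\theta}^r$ and
$\omega_B^2\varphi\lesssim\inf_B\varphi$, so \eqref{test} passes from $w$ to $w'$.

At scale $L$ we have $|F_\theta|^2\lesssim\phi_{\theta,L}*|F_\theta|^2$, so we may replace
$w_\theta$ by $(\phi_{\theta,L}*w_\theta^r)^{1/r}$. By \eqref{test} this is
$\lesssim K^{3(d+2)}m_L^{1/r}$. The total loss is $L^{O(\e)}$. \qed

\begin{proposition}\label{sparse}
Let $0<c_0\le c_1$. There is $p_0<p_c$, depending only on $c_0$ and $d$, such that for
$p_0\le p\le p_c$, every $R$-family $F$ and every $L\le R$,
\[
\|F^{R/L}\|_{p,R/L}^p\lesssim L^\e\max_{M\le L}M^{c_0}\int\Sigma_M(F)^{p/2}\,d\mu_R .
\]
\end{proposition}

\pf By rescaling, at the cost of a factor $\log 2L$, we may take $R=L$. We may also assume
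that $L$ is large and that $F$ lives on $0\le t<L^2$. Denote the maximum by $[F]^p$; then
$\|F\|_{p,L}\lesssim[F]$. Let $\alpha>0$, and suppose that
\begin{equation}\label{hyp}
\|F^1\|_p\lesssim L^\alpha[F]
\end{equation}
for all $L$ and $F$, with constants depending on $C_0$ and $E$. By Lemma \ref{lossy} this
holds for some $\alpha$. We will deduce it for $(1-\eta_2)\alpha+\e$, where $\eta_2>0$
depends only on $c_0$ and $d$. Iteration then finishes the proof.

Let $M\approx L^{1/3}$ with $M^3\le L$, and let $\ell\approx L^{\eta_2}$ and
$\Lambda_0=\ell^{10d}$. We take $\eta_2$ small, and then $p_0$ so close to $p_c$ that
$\gamma=\gamma(p)$ is much smaller than $\eta_2c_0$. Let $X\subset\X$ be a finite set in
$\{0\le t<L^2\}$. We claim that
\begin{equation}\label{weak}
\|F^1\|_{\ell^2(X)}\lesssim(L/\ell)^\alpha[F]\,|X|^{1/2-1/p}.
\end{equation}

For each $L$-cap $\sigma$, tile $\{0\le t<L^2\}$ by {\em plates} $\pi$, on which $Y_\sigma$
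ranges over a unit cube and $Z_\sigma$ over an $L$-cube. We identify $\pi$ with
$\sigma\times\pi$. For each $L/M$-cap, tile space by its envelopes, and let
$\overline\Sigma$ be the average of $\Sigma_M(F)$ over each tile. Call $\pi$ {\em dense} if
$\sup_\pi|F|^2\le M^{c_0/p}\,\overline\Sigma$ at some point of $\pi$, and {\em sparse}
otherwise.

For a sparse plate choose $I(\pi)\in\I_{L/\ell}$ maximizing $|X_I\cap\Lambda_0\pi|$. Write
$\pi\sim I$ if $I$ is equal or adjacent to $I(\pi)$. On each $I\in\I_{L/\ell}$ we split $F$
into three parts.

\medskip{\it Dense plates.}
Let $A$ be their union. Each plate meets $O(1)$ tiles, so by Jensen's inequality
\[
\|\chi_AF\|_{p,L}^p\lesssim M^{c_0/2}\int\Sigma_M(F)^{p/2}d\mu_L\le M^{-c_0/2}[F]^p .
\]
Since $\gamma$ is small, Lemma \ref{lossy} gives $\|(F|_A)^1\|_p\lesssim[F]$.

\medskip{\it Sparse plates with $\pi\sim I$.}
Let $F_I$ be the restriction of $F$ to their union. Let $\Psi$ be the $L/\ell$-family equal
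to $(F_I)^{L/\ell}$ on each $I$. For $M'\le L/\ell$, Lemma \ref{average} and the second
estimate in \eqref{trivial} give
\[
\int\chi_I\Sigma_{M'}(\Psi)^{p/2}d\mu_{L/\ell}\lesssim
\ell^{p\gamma}\int\Sigma_{\ell M'}(F_I)^{p/2}d\mu_L+M'^{-c_1}\|F_I\|_{p,L}^p .
\]
Each plate is related to at most three intervals. Summing over $I$ with \eqref{tilde}, and
using $p\ge2$ and $p\gamma\le c_0$, we get $[\Psi]\lesssim[F]$. By \eqref{hyp},
$\|\Psi^1\|_p\lesssim(L/\ell)^\alpha[F]$. So, by H\"older's inequality, the first two parts
satisfy \eqref{weak}.

\medskip{\it Sparse plates with $\pi\not\sim I$.}
Let $A_I$ be their union, and let $m^I$ be the weight $m_L$ for the set $X_I$. Let $\B$ be
the set of pairs $(x,\sigma)$ such that $x\in X_I\cap\Lambda_0\pi$, for some $I$ and some
plate $\pi\subset A_I$ with cap $\sigma$. Then
\[
\int_{A_I}m^Id\mu_L\lesssim L^{-n}|\B|+\Lambda_0^{-1}|X| .
\]
We check the hypotheses of Lemma \ref{tangency}, with $R=L$ and $\beta=c_0/12$.

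By the choice of $I(\pi)$, there is an at most $\ell^2$-to-one map from
$X\cap\Lambda_0\pi$ to $X_{I(\pi)}\cap\Lambda_0\pi$. These maps give each pair of $\B$ a
partner, in an $O(\ell^2\Lambda_0^d)$-to-one way. The partner is $O(\Lambda_0)$-tangent to
$x$, since $|t-t'|\ge L^2/\ell^2$. This gives (a) for small $\eta_2$.

On a sparse plate $\widetilde F^2\gtrsim M^{c_0/6}\,\overline\Sigma$, as $p\le6$. So the
sparse plates fill a fraction $\lesssim M^{-c_0/6}$ of each product of an $L/M$-cap with
one of its tiles. Their $C\Lambda_0$-dilates fill a fraction
$\lesssim\Lambda_0^{2d+2}M^{-c_0/6}$. This gives (b).

Hence $\int_{A_I}m^Id\mu_L\lesssim\Lambda_0^{-1}|X|$ if $\eta_2$ is small. Let $r_1$ be dual
to $p/2$. We may assume that $r\le r_1\le n+2$. Since $m^I\lesssim L^{n+2}$, we have
$(m^I)^{1/r}\lesssim L^{2\gamma}(m^I)^{1/r_1}$. By Lemma \ref{refined}, the slowness of
$m^I$ and H\"older's inequality,
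\begin{align*}
\sum_I\sum_{x\in X_I}|(F|_{A_I})^1(x)|^2
&\lesssim L^\e\sum_I\int_{A_I}|F|^2(m^I)^{1/r}d\mu_L\\
&\lesssim\ell^2L^{2\gamma+\e}\Lambda_0^{-1/r_1}\|F\|_{p,L}^2|X|^{1/r_1}
\lesssim[F]^2|X|^{1-2/p}.
\end{align*}
This proves \eqref{weak}.

\medskip
The estimate \eqref{weak} bounds $F^1$ in $\ell^{p,\infty}(\X)$. On a cube $B$ of side
$L^3$ this controls the $\ell^p$ norm, up to a factor $\log L$. Apply this to
$F|_{\Theta\times3B}$ and sum over $B$ by \eqref{tilde}. The remainders gain any power of
$L$, by \eqref{Pbound}. We obtain \eqref{hyp} with exponent $(1-\eta_2)\alpha+\e$. \qed


\section{Proof of Theorem \ref{thm2}}\label{s-thm2}

\noindent\underline{Proof of \eqref{Fc}.}
By interpolation with \eqref{trivial}, we may take $p<p_c$ so close to $p_c$ that Lemma
\ref{average} applies, and Proposition \ref{sparse} applies with $c_0=c_1$. Let $D$ be the
best constant in \eqref{Fc} over all $H$ in our class and all $N\le N_0$, for a fixed
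$C_0$. It is finite by Lemma \ref{lossy}. By rescaling,
$\|F^T\|_{p,T}\le D(N/T)^{\gamma(p)}\|F\|_{p,N}$. So for $M\le L\le N$, Lemma
\ref{average} gives
\[
\int\Sigma_M(F^L)^{p/2}d\mu_L\lesssim
(N/L)^{p\gamma(p)}(1+M^{-c_1}D^p)\|F\|_{p,N}^p .
\]
Apply Proposition \ref{sparse} to $F^L$, and use Lemma \ref{lossy} if $N<L$. We get
\[
D^p\le C_\e L^{\e-p\gamma(p)}(L^{c_1}+D^p)+C_L .
\]
Since $\gamma(p)>0$, a fixed large $L$ gives $D\lesssim1$, independently of $N_0$. \qed

\bigskip
\noindent\underline{Proof of \eqref{Fd}.}
If $\lambda\le N^{-n/2}$, use \eqref{trivial} and Chebyshev's inequality. Otherwise we may
assume that $\lambda\le1$, and choose $R\le N$ with $(R/N)^{n/2}\approx\lambda$. Put
\[
\Phi=\lambda^{-1}F^R,\qquad V=\lambda^{-p_c}\|F\|_{2,N}^2 .
\]
We must show that $|\{|\Phi^1|>1\}|\lesssim V$. For every $p<p_c$ close to $p_c$, the
estimate \eqref{Fc}, Lemma \ref{average} and the bound $|F|\le1$ give
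\begin{equation}\label{atR}
\|\Phi\|_{p,R}^p\lesssim V,\qquad\Sigma_M(\Phi)\lesssim1+W^2\quad
\hbox{with}\quad\|W\|_{p,R}^p\lesssim M^{-c_1}V .
\end{equation}

For dyadic $b\ge1$ let $\Psi=\Psi_b=b^{-1}\Phi|_{\{b<|\Phi|\le2b\}}$ and $V_b=b^{-p_c}V$.
Write $A\lessapprox B$ if $A\le C_\e b^\e B$ for all $\e>0$. Letting $p$ approach $p_c$ in
\eqref{atR}, we have $\int\Sigma_M(\Psi)d\mu_R\lesssim\|\Psi\|_{2,R}^2\lessapprox V_b$. Also
$\Sigma_M(\Psi)\lesssim\min(1,b^{-2}(1+W^2))$. Treating the sets $W\le1$ and $W>1$
separately, we obtain
\[
\int\Sigma_M(\Psi)^{p_c/2}d\mu_R\lessapprox(b^{-4/n}+M^{-c_1})V_b .
\]
Let $L\approx b^{100/c}$, with $c$ as in Proposition \ref{middle}. By H\"older's inequality
there is $c_2=c_2(d)\in(0,c_1]$ such that
\begin{equation}\label{decay}
\int\Sigma_M(\Psi)^{p/2}d\mu_R\lessapprox M^{-c_2}V_b,\qquad
M\le\min(R,L^2),\quad|p-p_c|\le1/n .
\end{equation}

We claim that there is $p_2=p_2(d)<p_c$ such that, for each $\e>0$ and all $b\ge b_1(\e)$,
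\begin{equation}\label{claim}
|\{|\Psi^1|>\lambda_*\}|\lesssim b^\e\lambda_*^{-p_2}V_b,\qquad b^{-2}\le\lambda_*\le1 .
\end{equation}
Choose $p_1\in[p_c-1/n,p_c)$ in the range of Proposition \ref{sparse} for $c_0=c_2$. If
$R\le L^2$, that proposition and \eqref{decay} give \eqref{claim} for any $p_2\ge p_1$.

Assume now that $R>L^2$. Let $X=\{x\in\X:|\Psi^1(x)|>\lambda_*\}$, $p_+=p_c+1/n\le7$, and
$\nu=C\lambda_*^{-p_+}\lesssim b^{14}$. By \eqref{heavy} and \eqref{Fa}, the family
$\Psi_0=\Psi|_{\{m_R\le\nu\}}$ has $|\Psi_0^1|>\lambda_*/2$ on half of $X$. It inherits
\eqref{decay} by \eqref{tilde}, and $\Psi_0/(C\nu)$ is light. Let $\Psi'=\Psi_0^L|_\Omega$
be given by Proposition \ref{middle}, with $R$ in place of $N$. For large $b$, \eqref{mid1}
shows that $|(\Psi')^1|>\lambda_*/4$ on half of $X$.

We estimate $\Sigma_M(\Psi')$, $M\le L$, at two exponents. Proposition \ref{sparse} from
$R$ to $R/L$, followed by \eqref{mid2}, gives
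\[
\int\Sigma_M(\Psi')^{p_1/2}d\mu_L\lesssim\|\Psi'\|_{p_1,L}^{p_1}
\lessapprox V':=V_b+\nu^6L^{-c}|X| .
\]
At the exponent $p_+$, use \eqref{tilde} and apply Lemma \ref{average} to $\Psi_0$. Here
$\gamma(p_+)<0$, and $\|\Psi_0^T\|_{p_+,T}^{p_+}\lessapprox V_b$ by \eqref{Fa}. Also
$\Sigma_{MR/L}(\Psi_0)$ is an average of $\Sigma_M(\Psi_0)$, so it is controlled by
\eqref{decay}. Hence
\[
\int\Sigma_M(\Psi')^{p_+/2}d\mu_L\lessapprox M^{-c_2}V_b .
\]
By H\"older's inequality there is $c_3=c_3(d)\in(0,c_1]$ such that
$\int\Sigma_M(\Psi')^{p/2}d\mu_L\lessapprox M^{-c_3}V'$ for all
$p\in[\frac12(p_1+p_c),p_c]$. Choose $p_2<p_c$ in this interval and in the range of
Proposition \ref{sparse} for $c_0=c_3$. Then
\[
\lambda_*^{p_2}|X|\lesssim\|(\Psi')^1\|_{p_2}^{p_2}\lessapprox V_b+b^{-16}|X| .
\]
As $\lambda_*^{p_2}\ge b^{-12}$, the last term can be absorbed for large $b$. This proves
\eqref{claim}.

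Take $\e=(p_c-p_2)/8$ and $\lambda_*=b^{-1-\e}$ in \eqref{claim}. We get
$|\{|b\Psi_b^1|>b^{-\e}\}|\lesssim b^{-\e}V$ for $b\ge b_1$. Enlarge $b_1$ so that
$\sum_{b\ge b_1}b^{-\e}\le1/2$. The remaining part $\Phi_0=\Phi|_{\{|\Phi|\le b_1\}}$
satisfies $\|\Phi_0\|_{p_+,R}^{p_+}\lesssim V$ by \eqref{atR}. So
$|\{|\Phi_0^1|>1/2\}|\lesssim V$ by \eqref{Fa}. Adding these estimates proves \eqref{Fd}.
\qed

\bigskip
\noindent\underline{Proof of \eqref{Fe}.}
By \eqref{Fd}, the operator $\Phi\mapsto(P\Phi)^1$ is of restricted weak type $(p_c,p_c)$.
It is also bounded on $L^\infty$. By real interpolation its $L^p$ norm is $O(1/(p-p_c))$
for $p_c<p\le p_c+2$. Take $p=p_c+1/\log(2N)$ and interpolate with the $L^2$ bound $O(N)$,
which enters with exponent $O(1/\log(2N))$. \qed


\section{$k$-cones and examples}\label{s-ex}

A nondegenerate surface has rank $d$. On a cone over a nondegenerate surface, the normal is
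constant along rays and the second fundamental form is nondegenerate on cross-sections, so
the rank is $d-1$.

A $k$-cone is built from $k+1$ smooth convex bodies with positive curvature, lying in
parallel copies of $\R^{n+1}$. It is the union of the simplices spanned by boundary points
with a common outer normal $\omega\in S^n$. Let $h_0,\dots,h_k$ be the support functions of
the bodies. After an affine map, the $k$-cone consists of the points
\[
\Big(\alpha_1,\dots,\alpha_k,\ \sum_{i=0}^k\alpha_i\nabla h_i(\omega)\Big),
\qquad\alpha_i\ge0,\quad\sum_{i=0}^k\alpha_i=1 .
\]
The vector $(h_0(\omega)-h_1(\omega),\dots,h_0(\omega)-h_k(\omega),\omega)$ is normal at
such a point, and it does not depend on $\alpha$. In the directions of $\omega$, the second
fundamental form is a nonzero multiple of $\sum\alpha_iD^2h_i(\omega)|_{\omega^\perp}$,
which is positive definite. This remains true for $\alpha$ slightly outside the simplex.
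Hence every $k$-cone is a definite surface of rank $n$.

Now let $S$ be any surface of rank $n$ with nonempty relative interior, and let
$N\approx\delta^{-1/2}$. Take $\approx N^n$ sectors. If the $\widehat{f_a}$ are nonnegative
bumps adapted to them, with $f_a(0)=1$, then $|f|\gtrsim N^n$ near $0$ and
$\|f\|_{p,\delta}^p\approx N^{2n+2}$. So the powers of $\delta$ in Theorem \ref{thm1} cannot
be improved. Next fix a Schwartz function $\varphi$ with spectrum in a small ball and
$|\varphi|\ge1$ on a large ball. If $f_a=\pm e^{ia\cdot x}\varphi(\delta x)$ with random
signs, Khinchin's inequality shows that the power in Theorem \ref{thm2}(ii) cannot be
improved.

Finally, let $S$ be the cylinder $\{(s,u,|u|^2):\ |s|\le1,\ u\in[0,1]^n\}$, and let
\[
f(x)=\varphi(\delta x)\sum_{j\in\{1,\dots,N\}^n}e^{i(j\cdot z/N+|j|^2t/N^2)}.
\]
This is Bourgain's example \cite{B}. For odd $q\le N^{1/2}$, the sum has size
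$\approx N^nq^{-n/2}$ on the major arcs with denominator $q$. These fill a fraction
$\approx\phi(q)q^nN^{-n-2}$ of a period, where $\phi$ is Euler's function. Summing over $q$
gives
\[
\|f\|_{p_c}^{p_c}\gtrsim N^{n+2}\delta^{-d-1}\log N .
\]
On the other hand, both $\delta^{-1}\|f\|_{2,\delta}^2$ and the $p_c$-th power of the right
side of \eqref{main} are $\approx N^{n+2}\delta^{-d-1}$. So \eqref{main} fails at $p=p_c$ by
a factor at least $c(\log N)^{1/p_c}$, and \eqref{logform} is sharp.


\end{document}
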